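# The monodromy conjecture for Newton nondegenerate singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local motivic monodromy conjecture for every Newton nondegenerate polynomial, in any dimension and with no condition on the Newton polyhedron. We also prove the strong conjecture, that poles are roots of the Bernstein–Sato polynomial, for a general polynomial with any prescribed support.

## 1. Introduction

Let $A\subset\mathbb N^n\setminus\{0\}$ be finite and nonempty, and let $f=\sum_{a\in A}c_ax^a$ with $c\in(\mathbb C^*)^A$. Put $\Gamma=\operatorname{conv}(A)+\mathbb R^n_{\ge0}$. We call $f$ *nondegenerate* if, for each compact face $G$ of $\Gamma$, the polynomial $f_G=\sum_{a\in G}c_ax^a$ has no critical point in $(\mathbb C^*)^n$.

Let $Z_f(T)\in\mathcal M[[T]]$ be the motivic zeta function of $f$ at the origin [DL]. Here $\mathcal M=K_0^{\hat\mu}(\mathrm{Var}_{\mathbb C})[\mathbb L^{-1}]$, with the conventions of [BN, LPS]. The *monodromy conjecture* asserts that
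$$Z_f(T)\in\mathcal M\big[T,\ (1-\mathbb L^{-\nu}T^N)^{-1}:\ \nu/N\in\mathcal R\big]\tag{1}$$
for a finite set $\mathcal R$ such that each $e^{-2\pi i\alpha}$, $\alpha\in\mathcal R$, is a monodromy eigenvalue of $f$ at points arbitrarily near $0$. The *strong* conjecture asks that each $-\alpha$ be a root of the local Bernstein–Sato polynomial $b_{f,0}$.

**Previous results.** For nondegenerate $f$:

- Loeser [Lo] proved the strong form under nonresonance hypotheses.
- For $n=3$, the eigenvalue form is due to Lemahieu–Van Proeyen [LVP] (topological zeta function), Bories–Veys [BV] ($p$-adic and naive motivic), and Larson–Payne–Stapledon [LPS] (motivic).
- Esterov–Lemahieu–Takeuchi [ELT] proved the topological eigenvalue form for $n=4$.
- In arbitrary dimension, the best result is the motivic eigenvalue form for *simplicial* $\Gamma$ [LPS].

The general case was open even for the topological zeta function of isolated singularities; see [LPS] and the recent account in [E]. In other directions, the strong conjecture was recently proved for hyperplane arrangements [DY, Wu2] and for poles of order $n-1$ [E].

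**New results.** Regard the $c_a$ as indeterminates. Let $b_A(s)$ be the local Bernstein–Sato polynomial of $f$ at $0$ over the field $\mathbb C(c)$, and put $\mathcal R_A=\{\alpha:b_A(-\alpha)=0\}$. This is a finite set of positive rationals containing $1$.

**Theorem.** *For every $n$ and $A$:*

1. *Every nondegenerate $f$ with support $A$ satisfies (1) with $\mathcal R=\mathcal R_A$.*
2. *For $c$ in a dense Zariski open set, $b_{f,0}(-\alpha)=0$ for all $\alpha\in\mathcal R_A$.*
3. *For every nondegenerate $f$ with support $A$ and every $\alpha\in\mathcal R_A$, the number $e^{-2\pi i\alpha}$ is a monodromy eigenvalue of $f$ at points arbitrarily near $0$.*

Thus the monodromy conjecture holds for all nondegenerate polynomials, and the strong conjecture holds for general coefficients. By specialization [DL], the same follows for the local topological zeta function and, over a number field, for Igusa's local zeta function at almost all primes. We do not prove the strong form for special nondegenerate coefficients, and we do not compare pole orders with root multiplicities.

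**Method.** As in [Wu1], we work with products of powers with independent exponents, use the integer translations of these exponents, and localize in exponent space. Here the products come from expanding $f^s$ in the *monomials* of $f$. The functional equation then becomes a difference equation, which localizes to a relation in the cohomology of a toric variety. This produces roots from simplices (§2). Section 3 passes from simplices to arbitrary faces, and §§4–5 cancel all other candidate poles.

Our "exposed" simplices correspond to the $UB_1$ faces of [LPS], and Steps 2 and 4 in §2 adapt their use of maximal faces and intersection numbers. Our "deficient" faces are modelled on the $B_k$-polytopes of [ELT, Se]. Selyanin [Se] related those polytopes to dual defectivity.

We write $\ell_j$ for the $j$th coordinate, $\ell_I=\sum_{i\in I}\ell_i$, and $|v|=\sum v_j$. The rank $\operatorname{rk}$ of a set is the dimension of its linear span.

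## 2. A criterion for roots

Let $S$ be a finite family of vectors and $(\ell_j)_{j\in J}$ a family of linear forms. An index $j$ is *private to $a$ in $S$* if $\ell_j(a)=1$ and $\ell_j$ vanishes on the other members of $S$. We call $S$ *$J$-exposed* if some member has **exactly one** private index. For example, the support of $x+y^3$ is exposed and that of $xy+z^3$ is not.

**Proposition 1.** *Let $S\subset A$ be linearly independent and contained in a compact face of $\Gamma$. Let $w\in\mathbb R^n_{\ge0}$ have support $J$ and satisfy $\langle w,a\rangle\ge1$ on $A$, with equality on $S$. Suppose some $u\in\operatorname{span}S$ has $\ell_j(u)=1$ for all $j\in J$. If $S$ is not $J$-exposed, then $|w|\in\mathcal R_A$.*

We use the following standard facts [CLS, Ch. 12]. Let $\mathcal D$ be a finite list of rational linear forms, all positive at some common vector, with span $U$. Let $\zeta\in\operatorname{cone}\mathcal D$ lie in no proper rational subspace of $U$. Then
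$$\Pi(\mathcal D)=\Big\{t\in\mathbb R^{\mathcal D}_{\ge0}:\sum t_DD=\zeta\Big\}$$
is a simple polytope. Its faces correspond to the sublists $\Theta$ with $\zeta\in\operatorname{cone}(\mathcal D\setminus\Theta)$. The cohomology ring of its toric variety is
$$H(\mathcal D)=\operatorname{Sym}U\Big/\Big(\prod_{D\in\Theta}D:\ \zeta\notin\operatorname{cone}(\mathcal D\setminus\Theta)\Big).$$
This is also the ring of piecewise polynomials on the normal fan, modulo the ideal generated by linear functions. The class $D$ is the piecewise linear function equal to $1$ on the facet normal $t_D$ and $0$ on the other rays. It is zero if that facet is empty.

*Proof of Proposition 1.* Put $\alpha=|w|$, and suppose $b_A(-\alpha)\ne0$.

**Step 1: the difference equation.** Let $z_a$ be the coordinates on $\mathbb R^A$ and put $h=\sum z_a$. Pull back forms on $\mathbb R^n$ by $z\mapsto Az=\sum z_aa$. Let
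$$\mathcal D=(\ell_j)_{j\in J}\sqcup(-z_a)_{a\notin S},\qquad U=\operatorname{span}\mathcal D .$$
The vectors $\lambda$ supported on $S$ with $\ell_j(\lambda)=1$ for $j\in J$ form a translate of $U^\perp$. Choose one with $\lambda_a\notin\mathbb Z$ whenever $z_a\notin U$, and put
$$P=\{a:\lambda_a\in\mathbb Z_{>0}\}.$$
Then $z_a\in U$ for $a\in P$, and $h(\lambda)=w(\lambda)=\alpha$.

Take a functional equation
$$b_A(s)Ef^s=\mathsf Pf^{s+1},\qquad E\in\mathbb C[c,x],\quad E(c,0)\neq0,$$
where $\mathsf P$ is a differential operator with coefficients in $\mathbb C[c,x,s]$. Give $c^\kappa x^\beta\partial^\gamma s^m$ the degree $(A\kappa-\beta+\gamma,|\kappa|)$. Since $f$ is homogeneous, we may assume $E$ and $\mathsf P$ are homogeneous.

Choose $v\in\mathbb R^n_{>0}$ with $v\ge1$ on $A$ and $v=1$ on $S$. Both $h=w+(h-w)$ and $h-v$ lie in $\operatorname{cone}\mathcal D$. Fix a small $\delta>0$. Then choose $\zeta\in\operatorname{cone}\mathcal D$ very close to $h+\delta(h-v)$ and in no proper rational subspace of $U$.

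Among the monomials $c^\kappa x^\beta$ of $E$, any that maximizes $\zeta(\kappa)$ has $\beta=0$, since $v>0$. The exponents of two maximizers differ by a vector in $U^\perp\cap\ker A$, which is zero because $S$ is independent. Let $\kappa_0$ be the unique maximizer.

Divide the equation by $c^{\kappa_0}$. With $y_a=c_ax^a$ and $\theta_j=x_j\partial_j$, it now has
$$E=\sum E_ky^k,\qquad \mathsf P=\sum y^kp_k(s,\theta),\qquad k\in\mathbb Z^A .$$
Here $E_0\ne0$, and **every other term has $\zeta(k)<0$**. For the terms of $\mathsf P$, this holds because $h(k)=-1$.

Compare coefficients of $y^l$ for $l\in\mathbb N^A$ large and $s=|l|$. This gives an identity of rational functions of $l$:
$$b_A(|l|)\sum_kE_kg_k(l)=(|l|+1)\sum_kp_k\big(|l|,A(l-k)\big)g_k(l),\qquad g_k=\prod_a\frac{l_a!}{(l_a-k_a)!}.\tag{2}$$

**Step 2: a maximal choice.** For a face $\Theta$ of $\Pi(\mathcal D)$, put
$$S_\Theta=S\cup\{a:-z_a\in\Theta\},\qquad J_\Theta=\{j\in J:\ell_j\notin\Theta\}.$$
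Choose a maximal sublist $\Theta$, among faces, for which $S_\Theta$ is not $J_\Theta$-exposed. Replace $(S,J,\mathcal D)$ by $(S_\Theta,J_\Theta,\mathcal D\setminus\Theta)$. This leaves $U,\lambda,P,\zeta$ unchanged, and we will not need independence of $S$ again. Now $S$ is not exposed, but $S_\Theta$ is $J_\Theta$-exposed for every face $\Theta\neq\emptyset$.

Let $P_0$ be the set of members of $S$ that have a private index. They satisfy $\lambda_a=1$, so $P_0\subset P$. Put
$$\mathcal D^+=\mathcal D\sqcup(-z_a)_{a\in P\setminus P_0}.$$
If $j\in J$ and $\ell_j$ vanishes on $S\setminus P$, then $\ell_j(\lambda)=1$ forces $j$ to be private. So every member of $\mathcal D^+$ is positive at the vector whose coordinates are large on $(S\setminus P)\cup P_0$ and $-1$ elsewhere. Thus $H(\mathcal D^+)$ is defined.

**Step 3: the class $z_P=\prod_{a\in P}z_a$ vanishes in $H(\mathcal D^+)$.** Substitute $l=z-\lambda$ in (2) and multiply by $z_P$. The only poles of $g_k$ through $z=0$ are simple poles along $z_a=0$ with $a\in P$ and $k_a<0$. So each term becomes regular at $0$.

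The term indexed by $k$ is divisible by the product of all $D\in\mathcal D^+$ with $D(k)<0$:

- Suppose $\ell_j(k)<0$. The term comes from $\mathsf P$. Since $\mathsf P$ has polynomial coefficients, $p_k$ is divisible by $\theta_j+\ell_j(k)+1$, which becomes $\ell_j(z)$.
- Suppose $a\notin S$ and $k_a>0$. Then $g_k$ contains the factor $l_a=z_a$.
- Suppose $a\in P\setminus P_0$ and $k_a>0$. Then the factor $z_a$ of $z_P$ survives.

If $\zeta(k)<0$, then $\zeta\notin\operatorname{cone}\{D:D(k)\ge0\}$, so this product is a defining relation of $H(\mathcal D^+)$. Only the term $b_A(h(z)-\alpha)E_0z_P$ remains. Taking its lowest-degree part gives $z_P=0$ in $H(\mathcal D^+)$.

**Step 4: the class does not vanish.** The polytope $\Pi(\mathcal D)$ is the face of $\Pi(\mathcal D^+)$ cut out by the facets indexed by $P\setminus P_0$. It therefore suffices to show that $\prod_{a\in P_0}z_a$ is a nonzero class of top degree in $H(\mathcal D)$.

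Let $N$ be the vector space carrying the normal fan of $\Pi(\mathcal D)$. If $j$ is private to $a$, then
$$z_a=\ell_j+\sum_{b\notin S}\ell_j(b)(-z_b).$$
This represents $z_a$ by a piecewise linear function $\varphi_j\ge0$ on $N$. That function vanishes in the relative interior of the cone $\Theta$ exactly when $j\in J_\Theta$ and $j$ remains private in $S_\Theta$. Step 2 therefore gives:

$(*)$ *At each nonzero point of $N$, some $a\in P_0$ has exactly one private index $j$ with $\varphi_j=0$.*

Each $a\in P_0$ has at least two private indices. Fix one of them, $j_a$. The differences $\varphi_{j_a}-\varphi_j$, for the other private indices $j$ of $a$, are linear. As $a$ and $j$ vary they are independent, since they come from independent relations among the members of $\mathcal D$. By $(*)$ their only common zero is the origin, so they are coordinates on $N$.

Suppose some $a$ had three or more private indices. We could then find a nonzero point at which, for every member of $P_0$, the minimum of its functions $\varphi_j$ is attained at least twice. This contradicts $(*)$.

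So each $a$ has exactly two private indices $j_a,j_a'$, and the functions $x_a=\varphi_{j_a}-\varphi_{j'_a}$ identify $N$ with $\mathbb R^{P_0}$. Write
$$\varphi_{j_a}=\max(x_a,0)+\mu_a,\qquad\mu_a=\min(\varphi_{j_a},\varphi_{j_a'}).$$
By $(*)$, for $\emptyset\ne B\subset P_0$ the product $\prod_{a\in B}\mu_a$ vanishes identically on $\mathbb R^B$.

Pass to a simplicial refinement of the fan that also refines the orthants. Up to a positive factor, $\prod_{a\notin B}\max(x_a,0)$ is the class of a general fibre of the toric map to $(\mathbb P^1)^{P_0\setminus B}$. The fan of this fibre is the subfan in $\mathbb R^B$. Hence its product with $\prod_{a\in B}\mu_a$ is zero for $B\neq\emptyset$. Expanding, we find that $\prod_a\varphi_{j_a}$ has the class of $\prod_a\max(x_a,0)$, a positive multiple of a point. This contradicts Step 3. ∎

## 3. From simplices to arbitrary faces

Let $K\subset\mathbb N^n$ be a finite set on which some linear form $h$ equals $1$. A nonempty $I\subset\{1,\dots,n\}$ is *Cayley* for $K$ if $\ell_I\le1$ on $K$ and no $\ell_i$, $i\in I$, vanishes identically on $K$. Put $K[I]=\{a\in K:\ell_I(a)=1\}$. We call $K$ *deficient* if some Cayley set $I$ has
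$$\operatorname{rk}K[I]<2|I|.$$
A compact face is deficient if its vertex set is. The empty face is not deficient.

**Proposition 2.** *Let $B=K\sqcup S'\subset\mathbb N^n$ lie in a hyperplane $h=1$. Assume that $K$ is not deficient and that $S'$ is independent modulo $\operatorname{span}K$. Let $u\in\operatorname{span}B$ satisfy $\ell_j(u)=1$ for $j\in J$. Suppose every independent $S\subset B$ with $u\in\operatorname{span}S$ is $J$-exposed. Then some member of $S'$ has exactly one private index $j\in J$ in $B$.*

### 3.1. Contracting circuits

A *system* consists of:

- a finite family $B$ in a hyperplane $h=1$ of a vector space;
- a subset $M\subset B$ of marked members;
- a family $(\ell_j)_{j\in J}$ of linear forms with values in $\mathbb N$ on $B$;
- a vector $u\in\operatorname{span}B$ with $\ell_j(u)=1$ for all $j$.

It is *fully exposed* if every independent $S$ with $M\subset S\subset B$ and $u\in\operatorname{span}S$ is $J$-exposed.

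A *circuit* is a minimal dependent subfamily. A *matching* of a circuit $C$ is a set $I\subset J$ such that the functions $\ell_i|_C$, $i\in I$, are the indicators of pairs partitioning $C$.

**Lemma 3.** *In a system, let $B=C\sqcup S'$ have $C$ as its only circuit. Write its relation as $\sum\gamma_aa=0$, with sign classes $C_\pm$. Suppose $B\setminus Z$ is exposed whenever $\emptyset\ne Z\subset C_+$ and $u\in\operatorname{span}(B\setminus Z)$. Then either some member of $S'$ has exactly one private index in $B$, or $C$ has exactly one matching whose forms vanish on $S'$.*

*Proof.* Assume the first alternative fails. The solutions of $\sum\lambda_aa=u$ form a line. Partition $C_+$ into classes according to the point of this line at which $\lambda_a=0$.

Let $Z$ be a nonempty subset of one class, with corresponding point $\lambda$. Some $b$ has a unique private index $j$ in $B\setminus Z$. Then
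$$-\gamma_b=\sum_{a\in Z}\gamma_a\ell_j(a),\qquad\lambda_b=1 .$$
The first equation holds for any private index. It shows that members of $S'$ have the same private indices in $B\setminus Z$ as in $B$. Hence $b\in C_-$.

Choose $a\in Z$ with $\ell_j(a)>0$. Then $|\gamma_b|\ge\gamma_a$, with equality only if $\ell_j|_B$ is the indicator of $\{a,b\}$. Once $a$ is removed from $Z$, the member $b$ has no private index.

Start with a whole class and repeat. We obtain an ordering $a_1,\dots,a_m$ of the class and distinct members $b_1,\dots,b_m$ of $C_-$. Different classes give different members $b$, since $\lambda_b=1$ determines the point of the line. So we have an injection $C_+\to C_-$ that does not decrease $|\gamma|$. Since $\sum\gamma_a=0$, it is a bijection and all the inequalities are equalities. This gives a matching that vanishes on $S'$.

For uniqueness, suppose some $\ell_j|_B$ is the indicator of $\{a,b\}\subset C$. Then $a$ and $b$ have opposite signs and $\lambda_a+\lambda_b=1$, so they come from the same class. By construction, exactly one index joins $b_p$ to a member of $\{a_p,\dots,a_m\}$. The matching is therefore forced, successively at $b_1,b_2,\dots$. ∎

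Let $C$ be a circuit of a system containing at most one marked member. Its *contraction* is the following system.

- Divide the vector space by the differences of members of $C$.
- Replace $C$ by its common image $*$, and mark it.
- Keep the forms that vanish on $C$, and add one form $\ell_I$ for each matching $I$ of $C$.
- Replace $u$ by $u-(|C|/2-1)\,*$.

All the forms take the value $1$ on the new $u$.

**Lemma 4.** *Contraction preserves full exposure.*

*Proof.* Let $\{*\}\sqcup S'$ be independent, contain the marked members, and span the new $u$. Then $C\sqcup S'$ spans the old $u$ and has $C$ as its only circuit. Choose signs so that $C_+$ has no marked member. Lemma 3 applies to $C\sqcup S'$. In its first alternative a member of $S'$ has exactly one private index in $\{*\}\sqcup S'$. In its second, $*$ does. ∎

### 3.2. Choosing the circuits

Let $K$ be a nonempty rational configuration in a hyperplane $h=1$, with complex span $V$. For a linear relation $y\in\mathbb C^K$, define a symmetric form on $V^*$ by
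$$Q_y(\xi,\eta)=\sum_a y_a\xi(a)\eta(a).$$
Its kernel contains $h$. Let $\delta(K)$ be its corank for general $y$.

The cone over the dual variety of the toric variety $X_K$ is the closure of the torus translates of the space of relations. Differentiating shows that its codimension is $\delta(K)$. We call $K$ *nondefective* if $\delta(K)=1$. We use two known theorems.

**Furukawa–Ito** [FI, Theorem 1.3]. *There is a partition $K=E_1\sqcup\dots\sqcup E_r$ whose indicator functions are linear, and a subspace $W$ killed by them, such that $V/W$ is the direct sum of the images of the $\operatorname{span}E_s$ and $\delta(K)=r-\dim W$.*

**Curran–Cattani** ([CC]; see [CD, §§1, 3]; we state the Gale dual form). *If $K$ is nondefective and $|K|>1$, there is a chain $C_1\subset\dots\subset C_m=K$ of supports of relations such that the relations on $C_i$ form an $i$-dimensional space and, for $i<m$, some relation on $C_{i+1}$ has nonzero sum over $C_i$.*

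In the second theorem, $C_1$ is a circuit. After $C_i$ has been contracted to $*$, the family $\{*\}\cup(C_{i+1}\setminus C_i)$ is again a circuit. So an unmarked nondefective family can be contracted to a point by the operation of §3.1.

**Lemma 5.** *If $K\neq\emptyset$ is not deficient, it has a partition $K_1\sqcup\dots\sqcup K_q$ with linear indicators such that, for each $p$:*

- *$K_p$ is nondefective modulo the span of the earlier blocks; let $r_p$ be its rank there;*
- *no Cayley set $I$ for $K$ has $K[I]=K_p$ and $2|I|=r_p+1$.*

*Proof.* Consider any partition $(E_s)_{s\le r}$ with linear indicators $1_s$. For a relation $y$ on $K$, put $w_s(y)=\sum_{a\in E_s}y_aa$. These vectors form a subspace $U_s$. Write $U_X=\sum_{s\in X}U_s$, and let $W$ be the sum of all the $U_s$. Directly from these definitions,
$$V/W=\bigoplus_sV_s,\quad V_s=\operatorname{span}(E_s)/U_s,\qquad\operatorname{rk}\bigcup_{s\in X}E_s=\sum_{s\in X}\rho_s+\dim U_X,\tag{3}$$
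where $\rho_s=\dim V_s$.

View $Q_y$ as a map $V^*\to V$. It sends $1_s$ to $w_s(y)$, so $\delta(K)\ge r-\dim W$. By Furukawa–Ito, equality holds for some partition. Choose such a partition with **$r$ minimal**.

For general $y$, equality means that the $w_s(y)$ span $W$ and that $\ker Q_y\subset\operatorname{span}(1_s)$. Suppose $\xi\in V_s^*$ is in the kernel of the restriction of $Q_y$ to $V_s^*$. Then $Q_y\xi\in W$, so $\xi$ is a combination of indicators and hence a multiple of $1_s$. Thus this restriction has corank one.

Now choose, independently for each $s$, a general $y^s\in\mathbb C^{E_s}$ subject to $w_s:=\sum y^s_aa\in U_s$. Then $Q_{y^s}$ has corank one on $V_s^*$. Any $r-1$ of the $w_s$ span $W$, because this holds for the vectors $w_s(y)$, which sum to zero. By Rado's theorem, a subfamily of the $w_s$ is independent exactly when $\dim U_X\ge|X|$ for every subset $X$ of its indices.

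Call $s$ *special* if $E_s=K[I_s]$ for a Cayley set $I_s$ with $2|I_s|=\rho_s+1$. For a nonempty set $X$ of special indices, $\bigcup_{s\in X}I_s$ is Cayley. Nondeficiency and (3) give $\dim U_X\ge|X|$. So the special $w_s$ are independent. Extend them to a basis of $W$ chosen among the $w_s$.

Let $s_1,\dots,s_q$ be the indices outside this basis; none is special. Let $Y_p$ be the fundamental circuit of $s_p$, and put
$$X_p=Y_p\setminus(Y_1\cup\dots\cup Y_{p-1}),\qquad K_p=\bigcup_{s\in X_p}E_s .$$
The $Y_p$ cover all indices, since any $r-1$ of the vectors span $W$. By Rado's theorem, $U_{Y_p}$ is spanned by the basis vectors in $Y_p$. So modulo the earlier blocks, the vectors $(w_s)_{s\in X_p}$ form a circuit spanning $U_{X_p}$. By (3),
$$r_p+1=\sum_{s\in X_p}(\rho_s+1).\tag{4}$$

Rescale the $y^s$, $s\in X_p$, by nonzero constants so that together they form a relation $y$ on $K_p$ modulo the earlier blocks. Let $\xi\in\ker Q_y$. Pairing with the $1_s$ shows that $\xi\in\bigoplus V_s^*$. Pairing with the $V_s^*$ shows that $\xi=\sum\xi_s1_s$. Finally $\sum\xi_sw_s=0$ forces all $\xi_s$ to be equal. This proves the first property.

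Suppose $I$ violates the second. The space $\mathcal L=\operatorname{span}(\ell_i:i\in I)$ is isotropic for $Q_y$, because the $\ell_i$ are indicators of disjoint sets. It contains the kernel and has dimension $(r_p+1)/2$. Hence $\mathcal L^\perp=\mathcal L$.

Let $e$ be the rank of the restriction $\mathcal L\to W^*$. Since $\mathcal L$ kills $U_s$ for $s\notin X_p$, this is also the rank of the pairing of $\mathcal L$ with $\mathcal A=\operatorname{span}(1_s:s\in X_p)$. So $\mathcal A\cap\mathcal L$ has dimension $|X_p|-e$.

This intersection is an algebra of functions on $K_p$. It therefore defines a partition of $K_p$ whose parts are unions of sets $E_s$ and also unions of supports of the $\ell_i$. Merging the $E_s$ accordingly lowers $r$ by $e$. The new $W$ lies in the old one and is killed by $\mathcal L$, so its dimension drops by at least $e$. Minimality of $r$ gives $e=0$.

Thus each $E_s\subset K_p$ equals $K[I_s]$ for some $I_s\subset I$, and the forms $\ell_i$, $i\in I_s$, span an isotropic subspace of $V_s^*$. Hence $2|I_s|\le\rho_s+1$. By (4), equality holds for every $s\in X_p$. Then $s_p$ is special, a contradiction. ∎

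*Proof of Proposition 2.* Start with no marked members. Contract the blocks $K_1,\dots,K_q$ of Lemma 5 in turn to points $*_1,\dots,*_q$. This is possible because the indicators are linear: the relations on $K_p$ modulo differences within the earlier blocks are the same as those modulo their span.

The final family $\{*_1,\dots,*_q\}\sqcup S'$ is independent, and it is exposed by Lemma 4. Contracting a circuit $C$ lowers the dimension by $|C|-2$, so the final vector is
$$u-\sum_p\tfrac{r_p-1}{2}\,*_p.$$
A form private to $*_p$ would be a sum $\ell_I$ of original forms, with $I$ Cayley and $K[I]=K_p$. Evaluating it on the final vector gives $2|I|=r_p+1$, which Lemma 5 excludes. So some member of $S'$ has exactly one private form. The forms that vanish on every $*_p$ are exactly the original forms that vanish on $K$, and the proposition follows. ∎

## 4. Decomposing the zeta function

Let $f$ be nondegenerate. From now on, compact faces include the empty face.

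For a compact face $G$ and $\epsilon\in\{0,1\}$, consider the hypersurface $\{f_G=\epsilon\}$ in the torus with character lattice $\mathbb Z^n\cap\operatorname{span}G$. Give it the $\hat\mu$-action coming from quasi-homogeneity if $\epsilon=1$, and the trivial action if $\epsilon=0$. Put
$$y_\epsilon(G)=[f_G=\epsilon]-(\mathbb L-1)^{\operatorname{rk}G}/\mathbb L\ \in\mathcal M .$$
Let $N(v)=\min_\Gamma\langle v,\cdot\rangle$. For $G\ne\emptyset$, let $S_G=\sum\mathbb L^{-|v|}T^{N(v)}$, summed over the lattice points in the relative interior of the normal cone of $G$. Put $S_\emptyset=(T-1)^{-1}\sum_{G\neq\emptyset}S_G$.

The formula of Bultot–Nicaise [BN, Theorem 8.3.5] is
$$Z_f=\sum_{G\ne\emptyset}(\mathbb L-1)^{n-\operatorname{rk}G}\Big([f_G=0]\frac T{\mathbb L-T}+[f_G=1]\Big)S_G .$$
Since $y_0(\emptyset)\frac T{\mathbb L-T}+y_1(\emptyset)=\frac{T-1}{\mathbb L-T}$, it can be rewritten as a sum over all compact faces:
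$$Z_f=\sum_G(\mathbb L-1)^{n-\operatorname{rk}G}\Big(y_0(G)\frac T{\mathbb L-T}+y_1(G)\Big)S_G.\tag{5}$$

Suppose $G$ is deficient, with Cayley set $I$. For $I'\subset I$, let $G^{I'}$ be its face $\ell_{I'}=0$. Consider the following relation for a function $\phi$ on compact faces:
$$\sum_{I'\subset I}(\mathbb L-1)^{\operatorname{rk}G-|I'|-\operatorname{rk}G^{I'}}\phi(G^{I'})=0.\tag{6}$$
The exponents are nonnegative, and (6) determines $\phi(G)$ from the values on proper faces.

**Lemma 6.** *The functions $y_0$ and $y_1$ satisfy (6).*

*Proof.* For $i\in I$, choose a vertex $a_i$ of $G$ with $\ell_i(a_i)=1$, and put $t_i=x^{a_i}$. The torus of $G$ splits as $(\mathbb C^*)^I\times T'$, and
$$f_G=g_0+\sum_{i\in I}t_ig_i$$
with $g_0$ and the $g_i$ functions on $T'$. The exponents of the $g_i$, $i\in I$, span a space of dimension $\operatorname{rk}G[I]-|I|<|I|$.

At a common zero of these $g_i$ there would therefore be a nontrivial relation $\sum t_i\,dg_i=0$, say with support $I'$. It would give a critical point in the torus for the face $G\cap\{\ell_{I'}=1\}$. So there is no common zero.

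Hence $\{f_G=\epsilon\}\subset\mathbb A^I\times T'$ is an equivariant affine bundle over $T'$. Its class is
$$\mathbb L^{|I|-1}(\mathbb L-1)^{\operatorname{rk}G-|I|}=\sum_{I'\subset I}(\mathbb L-1)^{\operatorname{rk}G-|I'|}/\mathbb L.$$
Stratifying by which $t_i$ vanish gives (6). ∎

Let $\widetilde\Gamma\subset\mathbb R^{n+1}$ be the cone generated by the vectors $\hat e_j=(e_j,0)$ and $(a,1)$, where $a$ runs over the vertex set $A^\circ$ of $\Gamma$. We identify $a$ with $(a,1)$. Compact faces of $\Gamma$ correspond to faces of $\widetilde\Gamma$ containing no $\hat e_j$.

Order the generators with the $\hat e_j$ first, and let $\mathcal T$ be the pulling triangulation. On each nonzero face, it is a cone over the first generator of that face. In particular, every simplex containing no $\hat e_j$ lies in a compact face.

For each nondeficient compact face $K$, fix a maximal simplex $\tau$ of $\mathcal T$ in $K$. Put $t=\mathbb L/(1-\mathbb L)$. For compact $G\supset K$, define
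$$H_K(G)=\sum_{\sigma\in\operatorname{link}\tau,\ \sigma\subset G}t^{|\sigma|},\qquad\Phi_K(G)=(\mathbb L-1)^{\operatorname{rk}G-\operatorname{rk}K}H_K(G)\in\mathbb Z[\mathbb L].$$
Set both equal to $0$ if $G\not\supset K$. Note that $\Phi_K(K)=1$.

**Lemma 7.** *The function $\Phi_K$ satisfies (6).*

*Proof.* We may assume $K\subset G$. Split $I=I_1\sqcup I_2$, where $I_2$ consists of the indices whose forms vanish on $K$. For $\sigma$ in the link of $\tau$ in $G$ and $i\in I_2$, put $\sigma_i=\{a\in\sigma:\ell_i(a)=1\}$. Let $\sigma_0$ be the rest of $\sigma$, and let $I(\sigma)=\{i\in I_2:\sigma_i=\emptyset\}$.

Since $1+(\mathbb L-1)^{-1}=-t$, the left side of (6) is a power of $\mathbb L-1$ times
$$\sum_\sigma t^{|\sigma|}(-t)^{|I(\sigma)|}.\tag{7}$$

Fix $\sigma$. In the image of $\operatorname{cone}G$ modulo $\operatorname{span}(\tau\cup\sigma)$, take the slice where $\ell_i=1$ for $i\in I(\sigma)$. It is convex and nonempty, and it retracts onto its bounded cells. These cells are products of simplices. They are indexed by the simplices $\sigma\sqcup\bigsqcup_{i\in I(\sigma)}\rho_i$ of the link, with $\emptyset\neq\rho_i\subset\{\ell_i=1\}$. Taking Euler characteristics gives
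$$\sum_{(\rho_i)}\prod_i(-1)^{|\rho_i|-1}=1.$$
Inserting this into (7) and regrouping, we obtain
$$\sum_{\sigma:\ I(\sigma)=\emptyset}t^{|\sigma_0|}\prod_{i\in I_2}\big(t^{|\sigma_i|}+(-1)^{|\sigma_i|}t\big).$$
For such a $\sigma$, nondeficiency of $K$ gives
$$2|I|>\operatorname{rk}G[I]\ge2|I_1|+\sum_{i\in I_2}|\sigma_i|.$$
So some $|\sigma_i|$ equals $1$, and the corresponding factor is zero. ∎

By triangularity, there are $P_{\epsilon,K}\in\mathcal M$ such that $y_\epsilon=\sum_KP_{\epsilon,K}\Phi_K$ on nondeficient faces. By Lemmas 6 and 7 and induction on the face, this equality holds on all compact faces. Put
$$Z_K=\sum_G\Phi_K(G)(\mathbb L-1)^{n-\operatorname{rk}G}S_G=(\mathbb L-1)^{n-\operatorname{rk}K}\sum_GH_K(G)S_G .$$
Then (5) becomes
$$Z_f=\frac{(T-1)Z_\emptyset}{\mathbb L-T}+\sum_{K\ne\emptyset\text{ nondeficient}}\Big(P_{0,K}\frac T{\mathbb L-T}+P_{1,K}\Big)Z_K.\tag{8}$$

## 5. Cancellation of poles

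**Proposition 8.** *Let $K$ be nondeficient, and let $\alpha>0$ with $\alpha\notin\mathcal R_A$. For every real value $\mathbb L>1$, the function $Z_K$ has no pole on the circle $|T|=\mathbb L^\alpha$.*

*Proof.* For a rational polyhedron $\Pi\subset\mathbb R^{n+1}$, let $\mathrm{GF}(\Pi)=\sum_{x\in\Pi\cap\mathbb Z^{n+1}}\xi^x$, viewed as a rational function. This is additive on indicator functions and vanishes on polyhedra containing a line [Ba].

Take a variable $X_e$ for each generator $e$ of $\widetilde\Gamma$. Put $Y_e=1-X_e$ and $Y_\sigma=\prod_{e\in\sigma}Y_e$. Define a linear map on Laurent polynomials by
$$\chi(X^k)=\sum_{\theta\in\mathcal T\text{ maximal}}\mathrm{GF}\{x:\langle x,e\rangle\ge k_e\text{ for all }e\in\theta\}.$$
It has three properties.

**(a)** *For integral $x$, put $X^{[x]}=\prod_eX_e^{\langle x,e\rangle}$. Then $\chi(X^{[x]}p)=\xi^x\chi(p)$.* This follows by translation.

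**(b)** *We have $\chi(Y_\sigma p)=0$ if $\sigma\notin\mathcal T$. In general, the denominator of $\chi(Y_\sigma p)$ divides $\prod(1-\xi^\rho)$, where $\rho$ runs over the primitive normals of the facets of $\widetilde\Gamma$ containing $\sigma$.*

Indeed, for $p=X^k$ only the $\theta\supset\sigma$ contribute, and the inequalities indexed by $\sigma$ become equalities. The possible poles are simple and come from normals $\rho$ to walls containing $\sigma$. At an interior wall, the two adjacent polyhedra lie in a common cylinder in the direction $\rho$ and contain its opposite ends. The sum of their indicators is the indicator of the cylinder, plus that of their intersection, minus that of their common complement in it. The cylinder contributes zero, and the other two sets contain no ray in the direction $\pm\rho$. So this pole cancels.

**(c)** *For $\sigma\in\mathcal T$, we have $\chi(Y_\sigma)=\mathrm{GF}(\widetilde\Gamma^\vee\cap\sigma^\perp)$.* To see this, dualize the subdivision of $\widetilde\Gamma+\operatorname{span}\sigma$ by the cones $\theta+\operatorname{span}\sigma$ with $\theta\supset\sigma$. Duality preserves linear relations among indicators, and the duals of lower-dimensional cones contain lines [Ba].

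Now specialize $\xi^{(v,-m)}=\mathbb L^{-|v|}T^m$, which (b) permits. The generating function of the relative interior of the dual face of a compact face $G$ becomes $S_G$. This includes $G=\emptyset$. By (c),
$$\sum_GH_K(G)S_G=\chi\Big(Y_\tau\prod_j(1-Y_{\hat e_j})\prod_{a\in A^\circ\setminus\tau}(1+tY_a)\Big).\tag{9}$$
Here the contributions of a face containing some $\hat e_j$ cancel in pairs, by adding or removing its first generator. Note also that $1+tY_a=(1-\mathbb LX_a)/(1-\mathbb L)$.

Let $\mathfrak J$ be the ideal of those $p$ such that $\chi(pq)$ is regular on the circle for all $q$. Call a facet of $\widetilde\Gamma$ *critical* if its span contains $\mathbf u=(1,\dots,1,\alpha)$. Properties (a) and (b) give:

- $Y_\sigma\in\mathfrak J$ unless $\sigma$ is a simplex of $\mathcal T$ in a critical facet;
- if $\langle x,\mathbf u\rangle\ne0$ and $(1-X^{[x]})p\in\mathfrak J$, then $p\in\mathfrak J$;
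- $1-\mathbb LX^{[(e_i,0)]}\in\mathfrak J$ for each $i$.

For a set of generators $\sigma\supset\tau$, let $F(\sigma)$ be the smallest face containing it, and put $J(\sigma)=\{j:\hat e_j\notin F(\sigma)\}$. Let $R(\sigma)$ consist of $A^\circ\setminus\sigma$ together with the vertices in $\sigma\setminus\tau$ that have a private index $j\in J(\sigma)$ in $\sigma$. This set shrinks as $\sigma$ grows. We prove by descending induction on $\sigma$ that
$$p_\sigma:=Y_\sigma\prod_{a\in R(\sigma)}(1-\mathbb LX_a)\in\mathfrak J .$$
By (9), the case $\sigma=\tau$ proves the proposition. We may assume that $\sigma$ is a simplex in a critical facet. By induction, $Y_ep_\sigma\in\mathfrak J$ for every $e\notin\sigma$.

*Case 1: $\mathbf u\notin\operatorname{span}\sigma$.* Choose an integral $x\perp\sigma$ with $\langle x,\mathbf u\rangle\ne0$. Then $1-X^{[x]}$ lies in the ideal $(Y_e:e\notin\sigma)$. Hence $p_\sigma\in\mathfrak J$.

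*Case 2: $\mathbf u\in\operatorname{span}\sigma$.* Choose $(v,-m)$ in the relative interior of the face dual to $F(\sigma)$. Then $|v|=\alpha m$ and $m>0$. The vector $w=v/m$ has support $J=J(\sigma)$ and satisfies $|w|=\alpha$ and $w\ge1$ on $A$.

Put $S'=(\sigma\cap A^\circ)\setminus\tau$ and $B=(K\cap A^\circ)\sqcup S'$. The set $B$ lies in a compact face, and $w=1$ on $B$. Deleting the $\hat e_j$-terms from the expansion of $\mathbf u$ gives $u\in\operatorname{span}B$ with $\ell_j(u)=1$ for $j\in J$.

Since $\alpha\notin\mathcal R_A$, Proposition 1 shows that the hypothesis of Proposition 2 holds. So some $a\in S'$ has exactly one private index $i\in J$ in $B$, and hence in $\sigma$. Modulo the $Y_e$ with $e\notin\sigma$ and $\ell_i(e)>0$, we have $X^{[(e_i,0)]}\equiv X_a$. Therefore
$$1-\mathbb LX_a\in\mathfrak J+\big(Y_e:e\notin\sigma,\ \ell_i(e)>0\big).$$
For each such $e$ we have $a\notin R(\sigma\cup\{e\})$, because $i$ was the only private index of $a$. So replacing the factor $1-\mathbb LX_a$ of $p_\sigma$ by $Y_e$ gives a multiple of $p_{\sigma\cup\{e\}}$. Hence $p_\sigma\in\mathfrak J$. ∎

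## 6. Proof of the theorem

**Part 1.** For $G\ne\emptyset$, triangulate its normal cone using its own rays. A simplicial piece meeting the relative interior has at most $n-\operatorname{rk}G+1$ rays, and at least one of them has $N>0$. The rays with $N=0$ are coordinate rays, each contributing a denominator $1-\mathbb L^{-1}$. The factor $(\mathbb L-1)^{n-\operatorname{rk}G}$ clears these.

Thus $(T-1)Z_\emptyset$ and the $Z_K$ with $K\ne\emptyset$ are fractions with numerator in $\mathbb Z[\mathbb L^{\pm1}][T]$. Their denominators are products of factors $1-\mathbb L^{-\nu}T^N$ with $\nu,N>0$.

The product of the factors with $\nu/N\notin\mathcal R_A$ is monic in $T$ up to a unit. Divide the numerator by it. By Proposition 8, the remainder vanishes for every real $\mathbb L>1$, so it is zero. Since $1\in\mathcal R_A$, formula (8) now gives (1).

**Part 2.** Let $R=\mathbb C[c]$, and let $D_R$ be the Weyl algebra over $R$. Put
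$$M_k=D_R[s]f^{s+k}\ \subset\ \mathcal N=R[x,f^{-1},s]f^s,\qquad Q=M_0/\big(M_1+(s+\alpha)M_0\big).$$
By generic freeness, after inverting a nonzero element of $R$ we may assume that $\operatorname{gr}(M_0/M_1)$ and $\operatorname{gr}Q=R[x,\xi]/\mathfrak b$ are flat over $R$.

As in [Wu1], translation of $s$ identifies all the quotients $M_k/M_{k+1}$, and $\mathcal N=\bigcup_kM_k$. So $\mathcal N/M_0$ and $\mathcal N/M_1$ are flat over $R$. Consequently the formation of $Q$ and of $\operatorname{gr}Q$ commutes with specialization of $c$.

On any fibre, $-\alpha$ is a root of the local Bernstein–Sato polynomial exactly when $Q$ is nonzero at the origin, that is, when $\mathfrak b$ vanishes at $x=\xi=0$. For $\alpha\in\mathcal R_A$ this holds at the generic point of $\operatorname{Spec}R$, hence at every point.

**Part 3.** Let $\mathcal U\subset(\mathbb C^*)^A$ be the open set of nondegenerate coefficients, and let $F$ be the universal polynomial on $\mathbb C^n\times\mathcal U$. Let $\Psi$ be the summand with eigenvalue $e^{-2\pi i\alpha}$ of its perverse sheaf of nearby cycles.

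Choose a smooth subdivision of the normal fan of $\Gamma$ that leaves the coordinate cones with $N=0$ intact. It gives a proper map $\pi:Y\to\mathbb C^n$ that is an isomorphism where $f\neq0$. By nondegeneracy, over a neighbourhood of $\{0\}\times\mathcal U$ the divisor of $F\circ\pi$ has normal crossings relative to $\mathcal U$.

Local triviality upstairs and proper direct image give two facts in this neighbourhood. First, up to shift, $\Psi$ restricts on each slice $\mathbb C^n\times\{c\}$ to the corresponding nearby cycles of $f_c$. Second, the characteristic variety of $\Psi$ contains no nonzero covector pulled back from $\mathcal U$, so the slices are noncharacteristic. The formula for the characteristic variety of a noncharacteristic restriction [Ka, Theorem 4.7] then shows that the support of the restriction is the intersection of $\operatorname{supp}\Psi$ with the slice.

By the Malgrange–Kashiwara theorem, exponentials of roots of $b_{f,0}$ are monodromy eigenvalues at points arbitrarily near $0$. So Part 2 gives $(0,c)\in\operatorname{supp}\Psi$ for general $c$. The support is closed, so this holds for every $c\in\mathcal U$. ∎
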